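# Quantum Knizhnik–Zamolodchikov equation, Crossing Loops and the Lorentz Mirror Model

Claude

*Autonomous unpublished manuscript*

We prove that in the Lorentz mirror model on the square lattice with mirror density $8/9$, almost surely every light ray is periodic, and a given ray has length at least $N$ with probability of order $1/\log N$. Periodicity holds along the whole curve of anisotropic weights on which the model is integrable. The proof rests on a quadratic sum rule for the polynomial solution to the quantum Knizhnik–Zamolodchikov equation of the Brauer loop model, which gives the exact density of the infinite ray on a cylinder of odd perimeter. A loop-erasure argument, valid for all positive weights, carries this information to the plane.

12/2026

## 1. Introduction

Polynomial solutions to the quantum Knizhnik–Zamolodchikov ($q$KZ) equation describe loop models exactly on cylinders of any perimeter. Di Francesco and Zinn-Justin [1] computed partial sums of their components in the Temperley–Lieb case, by comparing polynomials at the points where two spectral parameters force a little arch. The enumerative conjectures behind that work have since been proved [2, 3]. Here we use the same method to find out what the loops do at large distances. We treat the model in which loops may cross, where the tools of percolation theory are not available.

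### 1.1. The Lorentz mirror model and the finiteness conjecture

Call $N,E,S,W$ the four edges at a vertex of $\mathbb Z^2$. Independently at each vertex, pair them in one of three ways, the *state* of the vertex:

$$
(WN)(SE)\ \text{ with probability } p_1,\qquad (WS)(NE)\ \text{ with probability } p_2,\qquad (WE)(NS)\ \text{ with probability } p_0 .
$$

The first two states are diagonal mirrors, and the third lets light go straight through. The edges are partitioned into *trajectories*, each closed or doubly infinite. We write $\gamma$ for the trajectory through the edge $o$ joining $(0,0)$ to $(0,1)$, and $|\gamma|$ for its number of edges.

The Lorentz mirror model of density $p$, due to Ruijgrok and Cohen [4], is the case $p_1=p_2=p/2$. It is a long-standing conjecture that for every $p>0$ all trajectories are almost surely closed; see [5, §13.3]. At $p=1$ the trajectories are the cluster boundaries of critical bond percolation, and the statement is known [5, 6]. To our knowledge it has not been established for any $p<1$.

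Kozma and Sidoravicius [7] showed, by a parity argument on odd cylinders, that $\gamma$ reaches distance $n$ with probability at least $1/(2n+1)$. Li [8] bounded the localization length on even cylinders by a power of the perimeter. For high dimensions and for loop weight $2$, see [9] and [10].

Field theory predicts that the conjecture is only barely true. Crossings should drive the model into a Goldstone phase [11], in which the probability that $|\gamma|\ge N$ decays like $1/\log N$ [12].

### 1.2. Integrable weights and the polynomial solution to the $q$KZ equation

Set $r(u)=(1+u)(2-u)$. The model satisfies the Yang–Baxter equation [13] when

$$
p_1=\frac{2(1-u)}{r(u)},\qquad p_2=\frac{2u}{r(u)},\qquad p_0=\frac{u(1-u)}{r(u)},\qquad 0<u<1 . \tag{1.1}
$$

It is then called the Brauer loop model. At $u=1/2$ the weights are $4/9,\,4/9,\,1/9$, which is the Lorentz mirror model of density $8/9$. We prove the following.

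**(i)** *For every $0<u<1$, almost surely all trajectories in $\mathbb Z^2$ are closed.*

**(ii)** *In the Lorentz mirror model of density $8/9$, there are constants $c,C>0$ such that*

$$
\frac{c}{\log N}\le \mathrm{Prob}(|\gamma|\ge N)\le\frac{C}{\log N}\qquad (N\ge2). \tag{1.2}
$$

*The lower bound holds for every $0<u<1$.*

Length and diameter are polynomially related, so (1.2) also holds for the diameter of $\gamma$.

Both results come from an exact formula. A cylinder of odd perimeter $L$ carries exactly one infinite trajectory. Let $P_L$ be the probability that it contains a given edge parallel to the axis.

**(iii)** *For every $0<u<1$ and every odd $L\ge3$,*

$$
P_L=\frac{d_{L-1}\,d_{L+1}}{d_L^{\,2}},\qquad
d_{2n}=\det_{0\le i,j<n}\binom{2i+2j+1}{2i},\qquad
d_{2n+1}=\det_{0\le i,j<n}\binom{2i+2j+3}{2i+1}. \tag{1.3}
$$

*Moreover $c/\log L\le P_L\le C/\log L$.*

The integers $d_L=1,1,3,7,55,307,\dots$ are the sums of the components of the Brauer ground state, studied by de Gier and Nienhuis [14]. The inhomogeneous ground state is a polynomial solution to the $q$KZ equation, by work of Di Francesco and Zinn-Justin [15] and of Knutson and Zinn-Justin [16]. Their result, recalled in Section 3.1, is the only substantial one that we quote.

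The closest precedent for (1.3) is due to Ikhlef and Ponsaing [17]. They found a ratio of the same shape for the probability that a percolation hull visits the boundary of a strip; see also [18]. Formula (1.3) concerns a bulk edge and crossing loops.

### 1.3. Plan

Section 2 is probabilistic and does not use integrability. It shows that $P_L$ controls the trajectories of the plane from both sides.

In Section 3 we prove two quadratic identities for the $q$KZ solution by a joint induction. Their homogeneous limit gives (1.3), and expresses $P_L$ through the value at $0$ of an orthogonal polynomial.

Section 4 combines the two parts. The estimate on orthogonal polynomials that it needs is proved in Appendix A.

## 2. Mirrors on a cylinder

### 2.1. Definitions

In this section $p_0,p_1,p_2$ are any positive numbers with sum $1$, and $p_*$ is the largest of them. The letters $c,C$ denote positive constants, which may depend on the weights and may change from line to line.

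The model in the plane is invariant under translations and under the exchange of the two coordinates. If $p_1=p_2$, it is also invariant under horizontal and vertical reflections.

Let $L\ge3$ be odd, and consider the same model on $(\mathbb Z/L\mathbb Z)\times\mathbb Z$. Call a row *blocking* if its first $L-1$ vertices have the states $(WN)(SE)$ and $(WS)(NE)$ alternately. Such a row joins its lower edges $1$ and $2$, then $3$ and $4$, and so on. Exactly one strand therefore passes from its lower side to its upper side.

Almost surely there are infinitely many blocking rows in both directions. The strands passing through two consecutive ones must be joined to each other. Hence there is exactly one infinite trajectory $\mathcal I$, and it runs from height $-\infty$ to height $+\infty$.

We set $P_L=\mathrm{Prob}(o\in\mathcal I)$, and $P_1=1$. Since $\mathcal I$ uses at least one of the $L$ vertical edges at each height, rotation invariance gives the bound of [7]:

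$$
P_L\ge 1/L . \tag{2.1}
$$

### 2.2. Loop erasure and the infinite trajectory

Call a trajectory of the plane *$L$-narrow* if no two distinct vertices on it are congruent modulo $(L,0)$. The link between the cylinder and the plane is the following.

*For every odd $L\ge3$, the trajectory $\gamma$ in the plane satisfies*

$$
P_L\ \le\ \mathrm{Prob}(\gamma\text{ is infinite or is not $L$-narrow})\ \le\ \frac{P_L}{1-p_*}. \tag{2.2}
$$

Proof. Say that a closed trajectory on the cylinder *wraps* if its edges contain a non-contractible cycle. Let $\mathcal A$ be the event that the trajectory $\bar\gamma$ through $o$ on the cylinder is closed and wraps.

One passage through a vertex determines its state. So the probability that a given closed trail is a trajectory is a product of weights, one for each of its distinct vertices. Projection is a bijection from the closed $L$-narrow trails through $o$ in the plane to the closed non-wrapping trails through $o$ on the cylinder, and it preserves this product. The middle term of (2.2) therefore equals $P_L+\mathrm{Prob}(\mathcal A)$. It remains to show that

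$$
\mathrm{Prob}(\mathcal A)\le\frac{p_*}{1-p_*}\,P_L . \tag{2.3}
$$

We shall graft $\bar\gamma$ onto $\mathcal I$ at a vertex that can be recognized afterwards. As in Fomin's work on total positivity [19], this vertex is selected by loop erasure.

Fix $M\ge1$. Follow $\mathcal I$ from $-\infty$, and let $v_0,v_1,\dots$ be its successive vertices, starting with its first visit to height $-M$. Put $a_0=0$ and define recursively

$$
w_k=v_{a_k},\qquad b_k=\max\{a: v_a=w_k\},\qquad a_{k+1}=b_k+1 .
$$

Then $w_0,w_1,\dots$ is a simple path from height $-M$ to height $+\infty$. The edges that $\mathcal I$ traverses between the times $a_k$ and $b_k$ form the *loop erased at $w_k$*, which may be empty. The erased loops are edge-disjoint.

Suppose that $\mathcal A$ occurs and that $\bar\gamma$ lies strictly above height $-M$. A non-contractible cycle separates the two ends of the cylinder, so some $w_k$ lies on $\bar\gamma$. For a vertex $w$, let $\mathcal A_w$ be the event that these conditions hold and that the first $w_k$ on $\bar\gamma$ is $w$.

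On $\mathcal A_w$, each of $\mathcal I$ and $\bar\gamma$ passes through $w=w_k$ exactly once. Change the state at $w$ to either of the other two. This inserts $\bar\gamma$, in one direction or the other, into $\mathcal I$ at time $a_k$.

Since $\bar\gamma$ avoids $w_0,\dots,w_{k-1}$, the new infinite trajectory has the same $w_0,\dots,w_k$. Its loop erased at $w$ is exactly $\bar\gamma$. Thus both new configurations belong to the event

$$
\mathcal B_w=\{\,o\text{ belongs to the loop erased at } w\,\}.
$$

In particular neither belongs to $\mathcal A_w$. Conditioning on all states other than the one at $w$, we obtain

$$
\mathrm{Prob}(\mathcal A_w)\le\frac{p_*}{1-p_*}\,\mathrm{Prob}(\mathcal B_w).
$$

The $\mathcal B_w$ are disjoint subsets of $\{o\in\mathcal I\}$. Summing over $w$ and letting $M\to\infty$ gives (2.3). ∎

### 2.3. Narrow trajectories are short

For the rate in (1.2) we must also control long narrow trajectories. The next statement plays the role of the polynomial localization bound of [8].

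*If $p_1=p_2$, then for every odd $L$,*

$$
\mathrm{Prob}(|\gamma|\ge 13L^{10})\le C\,P_L . \tag{2.4}
$$

Proof. We may assume $L\ge3$. Write $L=2\ell-1$, $m=2\ell$ and $h=2m+1=2L+3$. We first show that

$$
\mathrm{Prob}\big(\text{the ray entering }(0,1)\text{ from below visits }(L,1)\text{ before leaving the band }1\le y\le h\big)\ge cL^{-7}. \tag{2.5}
$$

Apply (2.1) and (2.2) with perimeter $h$. With probability at least $1/h$, some piece of trajectory inside $[-m,m]^2$ joins the origin to the boundary of this box. By symmetry, with probability at least $1/(2h)$ the box contains a piece of trajectory whose two end vertices have abscissae differing by $m$.

Let $v$ be a lowest vertex of such a piece. One of the two ends is at horizontal distance at least $\ell$ from $v$. Travel along the piece towards that end, starting at the last visit to $v$ and stopping when the horizontal distance from $v$ first equals $\ell$.

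There are $h^2$ choices for $v$ and two for the side, left or right. After a translation and a reflection, the following event thus has probability at least $1/(4h^3)$: some piece of trajectory starts at $(0,1)$, never returns there, and stays in

$$
D=[1-\ell,\ell-1]\times[1,h]
$$

until it leaves $D$ through the right side.

This event does not involve the state at $(0,1)$. Given the other states, that state joins $o$ to the first edge of the piece with probability at least $\min p_i$. Let $\alpha_j$ be the probability that the ray entering $(0,1)$ from below first leaves $D$ through the right side at height $j$. We have shown that $\sum_j\alpha_j\ge ch^{-3}$.

The reflection $x\mapsto L-x$ maps $D$ to a disjoint rectangle adjacent to it, and maps $(0,1)$ to $(L,1)$. By independence, the probability in (2.5) is at least

$$
\sum_{j=1}^h\alpha_j^2\ \ge\ \frac1h\Big(\sum_j\alpha_j\Big)^2\ \ge\ cL^{-7}.
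$$

Now follow $\gamma$ from $o$, starting upwards. Whether and where it first reaches height $jh+1$ depends only on the states at heights at most $jh$. If it does reach that height, (2.5) applies to the next band, whose states are independent of those below. A success in any band shows that $\gamma$ is not $L$-narrow. Hence

$$
\mathrm{Prob}(\gamma\text{ is closed, $L$-narrow and reaches height }kh+1)\le(1-cL^{-7})^k .
$$

The same bound holds for height $-kh$. Take $k=L^8$. An $L$-narrow trajectory reaching neither height has at most $2khL$ vertices, and so at most $4khL\le12L^{10}$ edges. Together with (2.2), this gives

$$
\mathrm{Prob}(|\gamma|\ge13L^{10})\le\frac{P_L}{1-p_*}+2e^{-cL}.
$$

By (2.1), the last term is at most $CP_L$. ∎

## 3. The polynomial solution to the $q$KZ equation

### 3.1. The $q$KZ equation for crossing loops

For odd $L$, a *link pattern* is an involution of $\{1,\dots,L\}$ with exactly one fixed point. We draw its pairs as arches, which may cross, and we join the fixed point to infinity. Three kinds of operators act on linear combinations of link patterns:

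- $f_i$ exchanges the points $i$ and $i+1$.
- $e_i$ joins the two strands ending at $i$ and $i+1$, and creates a new arch $(i,i+1)$. A closed loop is erased with weight $1$.
- $\varphi_i$ inserts an arch $(i,i+1)$ into a pattern of size $L-2$.

Define

$$
\check R_i(u)=\frac{2(1-u)+2u\,e_i+u(1-u)\,f_i}{r(u)} .
$$

We shall use the elementary relations

$$
\check R_i(u)\check R_i(-u)=1,\qquad \check R_i(1)=e_i,\qquad r(1-u)=r(u).
$$

For a list $z$ of variables, write $\rho_s(z)=\prod_j r(z_j-s)$. Note that $\rho_{-s-1}(-z)=\rho_s(z)$.

The result that we quote from [15, 16] is the following.

*For every odd $L$ there is a linear combination $\Psi_L(z_1,\dots,z_L)$ of link patterns, whose components are polynomials of total degree at most $(L-1)^2/2$, with $\Psi_1=1$ and*

$$
\Psi_L(\dots,z_{i+1},z_i,\dots)=\check R_i(z_i-z_{i+1})\,\Psi_L(\dots,z_i,z_{i+1},\dots), \tag{3.1}
$$

$$
\Psi_L(z_L,z_1,\dots,z_{L-1})=\sigma\,\Psi_L(z_1,\dots,z_L), \tag{3.2}
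$$

$$
\Psi_L\big|_{z_i=s,\ z_{i+1}=s+1}=\rho_s(z')\,\varphi_i\,\Psi_{L-2}(z'). \tag{3.3}
$$

*Here $\sigma$ is the rotation $j\mapsto j+1$, and $z'$ is the list of the other $L-2$ variables.*

The components are the multidegrees of the components of the Brauer loop scheme, which [16] treats in both parities. The odd case is also, up to sign, the leading coefficient in $z_{L+1}$ of the even case of [15].

**Example.** For $L=3$, the component with fixed point $k$ is $(1+z_{k-1}-z_k)(1+z_k-z_{k+1})$, with indices modulo $3$.

### 3.2. The sum of components

The facts in this subsection also appear in [15, 16]. We include their short proofs to fix the normalizations.

For any $L\ge0$, let $A$ be the antisymmetric matrix with entries

$$
A_{ij}=\frac{z_i-z_j}{1-(z_i-z_j)^2}\qquad(1\le i,j\le L).
$$

For odd $L$, add a last row and column with $A_{i,L+1}=1$. Set

$$
Z_L(z)=\epsilon_L\,\mathrm{Pf}(A)\prod_{1\le i<j\le L}\frac{1-(z_i-z_j)^2}{z_i-z_j}, \tag{3.4}
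$$

where $\epsilon_L=1$ for even $L$ and $\epsilon_L=(-1)^{(L-1)/2}$ for odd $L$. In particular $Z_0=Z_1=Z_2=1$.

The numerator in (3.4) is an antisymmetric polynomial, so $Z_L$ is a symmetric polynomial. Its degree is at most $\binom L2-\lfloor L/2\rfloor$. This equals $L(L-2)/2$ for even $L$ and $(L-1)^2/2$ for odd $L$. The substitution $z\mapsto-z$ multiplies (3.4) by $-1$ to this same power, which is even. Hence $Z_L(-z)=Z_L(z)$.

At $z_1=s$, $z_2=s+1$, only the terms of the Pfaffian containing $A_{12}$ survive. Each $k\ge3$ contributes a factor $-r(z_k-s)$ to the product, so

$$
Z_L(s,s+1,z')=\rho_s(z')\,Z_{L-2}(z'). \tag{3.5}
$$

*For odd $L$, the sum of the components of $\Psi_L$ is $Z_L$.*

Proof. The operator $\check R_i$ preserves the sum of components, so this sum is symmetric by (3.1). By (3.3), (3.5) and induction, it agrees with $Z_L$ on the $L(L-1)$ hyperplanes $z_j=z_i+1$. For $L\ge3$ this number exceeds the degree. ∎

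### 3.3. Quadratic sum rules

Let $\pi,\pi'$ be link patterns of sizes $m+k$ and $m+k'$, with $k+k'=2$. Glue their last $m$ points together, in order. This leaves two unglued points. Besides closed loops, the result consists of two paths, whose four ends are these two points and the two points at infinity. Define

$$
\langle\pi,\pi'\rangle_m=
\begin{cases}
1&\text{if both unglued points are joined to infinity,}\\
0&\text{if they are joined to each other,}
\end{cases}
$$

and extend bilinearly. This pairing is symmetric in its two arguments. The operators $e_i$ and $f_i$ acting on glued points are self-adjoint for it.

With $z=(z_1,\dots,z_m)$, put

$$
\begin{aligned}
F_m(x,y;z)&=\big\langle\Psi_{m+1}(x,z),\ \Psi_{m+1}(-y,-z)\big\rangle_m&&(m\text{ even}),\\
G_m(x,y;z)&=\big\langle\Psi_{m+2}(x,y,z),\ \Psi_{m}(-z)\big\rangle_m&&(m\text{ odd}).
\end{aligned}
$$

We need $F_m$. Its recurrence in the $z_j$ alone does not determine it, because the degree is too high. The missing conditions come from the points where $z_j$ meets $x+1$ or $y-1$, and there $F_m$ turns into $G_{m-1}$. We therefore compute both families together.

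*The following identities hold:*

$$
F_m(x,y;z)=Z_m(z)\,Z_{m+2}(x,y,z), \tag{3.6}
$$

$$
G_m(x,y;z)=r(x-y)\,Z_{m+1}(x,z)\,Z_{m+1}(y,z). \tag{3.7}
$$

Proof. We use induction on $m$. At $m=0$ both sides of (3.6) equal $1$.

*Step 1: symmetry.* By (3.1), exchanging $z_j$ and $z_{j+1}$ applies $\check R(u)$ to the first vector and $\check R(-u)$ to the second, where $u=z_j-z_{j+1}$. Both act on the same two glued points, so they cancel. Thus $F_m$ and $G_m$ are symmetric in $z$.

*Step 2: the hyperplanes $z_j=z_i+1$.* Let $m\ge2$ and $z=(s,s+1,z')$. By (3.3), the first vector has an arch on the first two glued points, so it is fixed by the corresponding $e_i$. We may therefore apply $e_i=\check R_i(1)$ to the second vector without changing the pairing.

By (3.1) this replaces the arguments $(-s,-s-1)$ by $(-s-1,-s)$, and then (3.3) applies to the second vector too. The two arches form a closed loop, which can be removed. We obtain

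$$
F_m(x,y;s,s+1,z')=r(x-s)\,r(y-s)\,\rho_s(z')^2\,F_{m-2}(x,y;z'),
$$

and the same relation for $G_m$. By (3.5), the right-hand sides of (3.6) and (3.7) satisfy it as well. By induction and Step 1, the identity of index $m$ holds on the $m(m-1)$ hyperplanes $z_j=z_i+1$.

*Step 3: even $m\ge2$.* Let $z=(x+1,z')$. The first vector in $F_m$ becomes $\rho_x(z')\,\varphi_1\Psi_{m-1}(z')$. Its new arch joins the unglued point to the first glued point. The effect is that the first two points of the second vector are now unglued. Hence

$$
\begin{aligned}
F_m(x,y;x+1,z')&=\rho_x(z')\,G_{m-1}(-y,-x-1;-z')\\
&=\rho_x(z')\,r(y-x)\,Z_m(y,z')\,Z_m(x+1,z').
\end{aligned}
$$

The second line uses the induction hypothesis, the evenness of $Z_m$, and $r(x+1-y)=r(y-x)$. By (3.5) it equals $Z_{m+2}(x,y,x+1,z')\,Z_m(x+1,z')$.

Thus (3.6) holds on the $m$ hyperplanes $z_j=x+1$. Both of its sides are invariant under $(x,y,z)\mapsto(-y,-x,-z)$, so it also holds on the $m$ hyperplanes $z_j=y-1$.

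The difference of the two sides has degree at most $m^2$. It vanishes on $m(m-1)+2m>m^2$ distinct hyperplanes, so it is zero.

*Step 4: odd $m$.* Let $z=(y+1,z')$. The first vector in $G_m$ becomes $r(x-y)\,\rho_y(z')\,\varphi_2\Psi_m(x,z')$. This time the new arch unglues the first point of the second vector, so

$$
\begin{aligned}
G_m(x,y;y+1,z')&=r(x-y)\,\rho_y(z')\,F_{m-1}(x,y+1;z')\\
&=r(x-y)\,\rho_y(z')\,Z_{m-1}(z')\,Z_{m+1}(x,y+1,z').
\end{aligned}
$$

Since $\rho_y(z')Z_{m-1}(z')=Z_{m+1}(y,y+1,z')$, identity (3.7) holds on the $m$ hyperplanes $z_j=y+1$.

Next we exchange $x$ and $y$. On the two unglued points, $f_1$ leaves the pairing unchanged and $e_1$ makes it zero. With $u=x-y$, equation (3.1) gives

$$
G_m(y,x;z)=\frac{(1-u)(2+u)}{r(u)}\,G_m(x,y;z)=\frac{r(-u)}{r(u)}\,G_m(x,y;z).
$$

The polynomials $r(u)$ and $r(-u)$ are coprime, so $r(x-y)$ divides $G_m$. Hence (3.7) also holds on the hyperplanes $x-y=-1$ and $x-y=2$.

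The difference of the two sides has degree at most $m^2+1$. It vanishes on $m(m-1)+m+2=m^2+2$ distinct hyperplanes, so it is zero. ∎

**Example.** For $m=1$, the components given in Section 3.1 yield

$$
G_1=(1+x-y)\big[(1+z_1-x)+(1+y-z_1)\big]=r(x-y).
$$

### 3.4. Homogeneous limit

Return to the cylinder, now with the weights (1.1). Cut it across the $L$ vertical edges at the height of $o$, numbered so that $o$ is the first. Each half-cylinder connects these edges according to a random link pattern, and the two patterns are independent.

*Each of the two patterns has the law $\Psi_L(0)/Z_L(0)$.*

Proof. Let $T$ be the Markov operator that adds one row to the lower half-cylinder. Once a blocking row has been added, the pattern no longer depends on the initial one. So $T^k$ converges to an operator of rank one, and the fixed vectors of $T$ are the multiples of the desired law.

By (3.3),

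$$
\Psi_{L+2}(u-1,u,0,\dots,0)=r(u)^L\,\varphi_1\Psi_L(0).
$$

Apply in turn $\check R_2(u),\dots,\check R_{L+1}(u)$, then $\sigma$, then $\check R_1(1)=e_1$. By (3.1) and (3.2), the parameter $u$ travels once around and the left-hand side returns to itself.

On the right-hand side, one end of the arch is drawn across the $L$ strands, creating a row with weights (1.1). The final $e_1$ closes this row periodically and creates a new arch. The result is $r(u)^L\varphi_1T\Psi_L(0)$, so $T\Psi_L(0)=\Psi_L(0)$. The sum of the components is $Z_L(0)$, which is nonzero by (3.9) below.

The upper half-cylinder is the reflection of a lower one with parameter $1-u$, so it has the same law. ∎

The edge $o$ lies on $\mathcal I$ exactly when both of its halves are joined to infinity. Therefore $P_L=F_{L-1}(0,0;0)/Z_L(0)^2$, and (3.6) gives

$$
P_L=\frac{Z_{L-1}(0)\,Z_{L+1}(0)}{Z_L(0)^2}. \tag{3.8}
$$

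To evaluate $Z_L(0)$, expand $A_{ij}=\sum_{a,b\ge0}z_i^aB_{ab}z_j^b$. Here $B_{ab}=(-1)^b\binom{a+b}{a}$ if $a+b$ is odd, and $B_{ab}=0$ otherwise.

By the minor summation formula, the lowest-degree term of $\mathrm{Pf}(A)$ is, up to sign, the Vandermonde determinant times a Pfaffian minor of $B$. For even $L$ this minor has indices $0,\dots,L-1$. For odd $L$ the added row and column remove the index $0$. Separating even and odd indices gives $|Z_L(0)|=|d_L|$.

Now let $\mu$ be the positive measure on $[0,\infty)$ defined by

$$
\int g\,d\mu=\int_0^\infty g(x^2)\,x\,e^{-x}\,dx .
$$

Its moments are $\mu_k=(2k+1)!$. The Hankel determinants

$$
H_n=\det_{0\le i,j<n}\mu_{i+j},\qquad H'_n=\det_{0\le i,j<n}\mu_{i+j+1}
$$

are positive. Removing factorials from the rows and columns in (1.3), we find

$$
d_{2n}=\frac{H_n}{\prod_{k<2n}k!}>0,\qquad d_{2n+1}=\frac{H'_n}{\prod_{k<2n+1}k!}>0 . \tag{3.9}
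$$

Since $P_L>0$, formula (1.3) follows from (3.8).

Let $Q_n$ be the orthonormal polynomials of $\mu$. Their determinant formula gives $Q_n(0)^2=H_n'^{\,2}/(H_nH_{n+1})$. Combining this with (1.3) and (3.9), we arrive at

$$
\frac1{L\,P_L}=Q_n(0)^2,\qquad L=2n+1 . \tag{3.10}
$$

**Example.** Formula (1.3) gives $P_3=7/9$ and $P_5=7\cdot307/55^2=2149/3025$. The second value can be checked directly. The components of $\Psi_5(0)$ are $7$, $3$ and $1$, each occurring five times. A neighbouring pair is joined with total weight $17$, and any other pair with total weight $5$. The edge $o$ thus lies on a closed loop meeting the cut twice with weight $2(17^2+5^2)=628$. It lies on one meeting the cut four times with weight $4(11^2-7^2-3^2-1^2)=248$. Indeed $3025-628-248=2149$.

## 4. From the cylinder back to the plane

### 4.1. All trajectories are closed

By (3.10), the sum

$$
K(R)=\sum_{L\le R,\ L\text{ odd}}\frac1{L\,P_L}
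$$

is a Christoffel–Darboux kernel of $\mu$ evaluated at the origin. We show in Appendix A that

$$
c\log^2R\le K(R)\le C\log^2R\qquad(R\ge3). \tag{4.1}
$$

If $P_L$ were bounded below by a positive constant, $K(R)$ would be $O(\log R)$. Hence $\inf_LP_L=0$.

The upper bound in (2.2) now gives $\mathrm{Prob}(|\gamma|=\infty)=0$. By symmetry the same holds for the trajectory through each of the countably many edges. This proves (i).

### 4.2. The logarithmic law

Write $\theta(N)=\mathrm{Prob}(|\gamma|\ge N)$. This function is non-increasing, so it suffices to prove (1.2) for large $N$.

A trajectory with fewer than $L$ edges is closed and $L$-narrow. So (2.2) gives

$$
P_L\le\theta(L). \tag{4.2}
$$

For every $0<u<1$ and large $N$, it follows that

$$
C\log^2N\ \ge\ K(N^2)\ \ge\ \sum_{N\le L\le N^2,\ L\text{ odd}}\frac1{L\,\theta(N)}\ \ge\ \frac{c\log N}{\theta(N)} .
$$

This is the lower bound in (1.2).

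Now take $u=1/2$, so that (2.4) applies. For every odd $L\le R$ we have $\theta(13R^{10})\le CP_L$. Therefore

$$
c\log^2R\ \le\ K(R)\ \le\ \frac{C\log R}{\theta(13R^{10})}.
$$

Choosing $R=(N/13)^{1/10}$ gives the upper bound in (1.2). This proves (ii).

Finally, at $u=1/2$, inequalities (2.4) and (4.2) read $c\,\theta(13L^{10})\le P_L\le\theta(L)$. So $P_L$ is of order $1/\log L$. By (1.3), $P_L$ does not depend on $u$, and (iii) is proved.

### 4.3. Prospects

The finiteness conjecture remains open for densities other than $8/9$ and $1$. Inequality (2.2) holds for all positive weights. Together with (4.2), it shows that the conjecture at any density $0<p<1$ is *equivalent* to $\inf_LP_L=0$. Integrability was used only to verify this condition.

On the integrable curve, our upper bound in (1.2) requires $u=1/2$, because the proof of (2.5) uses a reflection. We expect the bound to hold for all $u$. We have also determined only the order of $P_L$. By (3.10), finding a limit for $P_L\log L$ is a question about the asymptotics of $Q_n(0)$.

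At density $8/9$, two edges at distance $n\ge2$ lie on the same trajectory with probability at most $C/\log^2n$. Indeed the trajectory must leave two disjoint boxes of size proportional to $n$ around them, and these two events are independent. This is the order predicted in [12]. We have not proved a matching lower bound.

## Appendix A. The Christoffel–Darboux kernel at the origin

We prove (4.1). It suffices to take $R=2n+1$ with $n\ge2$. By (3.10) and the Cauchy–Schwarz inequality,

$$
\frac1{K(2n+1)}=\min\Big\{\int g^2\,d\mu:\ \deg g\le n,\ g(0)=1\Big\}.
$$

Let $\omega(x)=1/(2\cosh(\pi x/2))$, which lies between $\tfrac12e^{-\pi|x|/2}$ and $e^{-\pi|x|/2}$. After rescaling $x$, the minimum above is within constant factors of

$$
\lambda_n=\min\Big\{\int_{\mathbb R}|x|\,f(x)^2\,\omega(x)\,dx:\ f\text{ even},\ \deg f\le2n,\ f(0)=1\Big\}.
$$

We must show that $\lambda_n$ is of order $1/\log^2n$.

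Write $\|\cdot\|$ for the norm of $L^2(\omega)$. The orthonormal polynomials of $\omega$ are the Meixner–Pollaczek polynomials $q_k$, defined by

$$
\sum_{k\ge0}q_k(x)\,t^k=\frac{e^{x\arctan t}}{\sqrt{1+t^2}},\qquad|t|<1 . \tag{A.1}
$$

Orthonormality follows from $\int e^{ax}\omega(x)\,dx=1/\cos a$. From (A.1) we also read off

$$
x\,q_k=(k+1)\,q_{k+1}+k\,q_{k-1},\qquad q_{2j}(0)=(-1)^j4^{-j}\binom{2j}j . \tag{A.2}
$$

In particular $q_{2j}(0)^2$ is of order $1/(j+1)$.

*Upper bound.* Put $\beta_j=\sum_{i=j}^n1/(i+1)$, and take

$$
f=\sum_{j=0}^n\beta_j\,q_{2j}(0)\,q_{2j}.
$$

Then $f(0)\ge c\log^2n$ and $\|f\|^2\le C\log^3n$. Since $(2j+2)\,q_{2j+2}(0)=-(2j+1)\,q_{2j}(0)$, the recurrence (A.2) gives

$$
xf=\sum_{j=0}^n\frac{2j+1}{j+1}\,q_{2j}(0)\,q_{2j+1}.
$$

Hence $\|xf\|^2\le C\log n$. By the Cauchy–Schwarz inequality,

$$
\lambda_n\le\frac{\|f\|\,\|xf\|}{f(0)^2}\le\frac C{\log^2n}.
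$$

*Lower bound.* On the circle $|t|=1-1/n$ we have $|\arctan t|\le\tfrac12\log(2n)\le\log n$. The mean of $|1+t^2|^{-1}$ over this circle is at most $C\log n$. Apply Parseval's formula to (A.1), and use $(1-1/n)^{4n}\ge2^{-8}$. This gives a constant $C_1\ge1$ such that

$$
\sum_{k\le2n}q_k(x)^2\le C_1\log n\qquad\text{for }|x|\le1/\log n .
$$

On this interval, every polynomial $f$ of degree at most $2n$ therefore satisfies

$$
f(x)^2\le C_1\log n\;\|f\|^2 . \tag{A.3}
$$

Let $\delta=1/(4C_1\log n)$. Since $\omega\le1/2$, inequality (A.3) shows that the interval $[-\delta,\delta]$ carries at most a quarter of $\|f\|^2$. Using (A.3) once more at $x=0$, we get

$$
\int_{\mathbb R}|x|\,f^2\,\omega\,dx\ \ge\ \frac34\,\delta\,\|f\|^2\ \ge\ \frac{c\,f(0)^2}{\log^2n}.
$$

Thus $\lambda_n\ge c/\log^2n$, and (4.1) follows. ∎
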